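\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\bbH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title{Regularity of isoperimetric sets on stratified Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove De Giorgi's regularity theorem for perimeter minimisers and isoperimetric sets, with respect to any smooth positive density, on every stratified Lie group which does not have the first Heisenberg group as a graded quotient. The boundary is a $C^\infty$ hypersurface outside a closed set of lower dimension. On every other stratified Lie group this is false. On the Heisenberg groups $\bbH^n$, $n\geq2$, we show moreover that the singular set has codimension greater than two in the boundary.
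\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper, we prove that solutions of the subelliptic isoperimetric problem have smooth boundary outside a small closed set, and we determine exactly the stratified Lie groups on which this holds. Nothing is assumed of the sets beyond finite perimeter. The groups covered include $\bbH^n$ for $n\geq2$, all $H$-type and M\'etivier groups other than $\bbH^1$, and groups of every step.

Our starting point is \cite{Qiu24}, where isoperimetric inequalities of optimal order were proved for measures $Z^{-1}e^{-N^p}d\xi$ defined by a homogeneous norm $N$. Such inequalities do not describe the sets which attain the profile, and even for Haar measure little is known about these in general. They exist and have Ahlfors regular boundary by \cite{LR03}. On $\bbH^n$ they were recently identified in \cite{CKL26a,CKL26b}, as conjectured by Pansu, by arguments which do not pass through a regularity theory for local minimisers.

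The lack of an analogue of De Giorgi's theorem \cite{DG61} is a basic open problem of the subject, see \cite[\S5]{Mon14a}. Smoothness has been known only under a priori assumptions, for instance for euclidean Lipschitz vanishing viscosity minimal graphs in $\bbH^n$, $n\geq2$ \cite{CCM10}. For general minimisers in these groups, the first steps of the classical scheme are available: Lipschitz approximation \cite{Mon14b,MS17}, a height estimate \cite{MV15}, and harmonic approximation under a stronger notion of minimality \cite{Mon15}. The first of these was extended to a class of step-two groups in \cite{PSV23}. To our knowledge, the scheme has not been completed on any nonabelian group.

Let $\G$ be a stratified Lie group with Lie algebra $\g=\g_1\oplus\cdots\oplus\g_\iota$, dilations $\delta_r$ and homogeneous dimension $Q$. An orthonormal basis $X_1,\dots,X_\ell$ of $\g_1$, $\ell\geq2$, defines the subgradient $\nabla$, the Carnot-Carath\'eodory distance $d$, and its balls $B_r(\xi)$, with $B_r=B_r(0)$. Hausdorff dimension refers to $d$. Smoothness and $C^k$ norms are euclidean, in exponential coordinates, and $x$ denotes the first layer component of $\xi\in\G$.

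A set $E$ has locally finite perimeter in an open set $\Omega$ if $\nabla\one_E=-\nu_EP(E;\cdot)$ there, for a Radon measure $P(E;\cdot)$ and a horizontal unit field $\nu_E$. We ignore Lebesgue null sets. Thus the interior and the exterior of $E$ consist of the points near which $E$ has full and zero measure respectively, and $\partial E$ is the rest of $\Omega$. Given $V\in C^\infty(\Omega)$, we write
\[ d\mu=e^{-V}d\xi,\qquad dP_\mu=e^{-V}dP. \]
Perimeters and volumes of two sets which agree outside a compact set are compared on a relatively compact neighbourhood of that set.

\begin{definition}
The set $E$ is \emph{isoperimetric} in $\Omega$ if $P_\mu(E)\leq P_\mu(F)$ whenever $E\triangle F\Subset\Omega$ and $\mu(F)=\mu(E)$. A point of $\partial E$ is \emph{regular} if near it $\partial E$ is a $C^\infty$ hypersurface with no characteristic points, that is no points at which all the $X_i$ are tangent. The remaining points of $\partial E$ form the relatively closed set $\Sing E$.
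\end{definition}

In particular perimeter minimisers, for which $V=0$ and there is no constraint on the volume of $F$, are isoperimetric.

\begin{definition}
A unit vector $\nu\in\g_1$ is \emph{generating} if $[\nu^\perp,\nu^\perp]=\g_2$, where $\nu^\perp$ is its orthogonal complement in $\g_1$. The group is \emph{hypergenerated} if every $\nu$ is generating.
\end{definition}

This class of groups comes from \cite{LNPV25}, and in step two from \cite{PSV23}. As we recall in \S\ref{S31}, it consists of the groups which do not have $\bbH^1$ as a graded quotient.

\begin{theorem}\label{thm1}
If $\G$ is hypergenerated, there is $\sigma=\sigma(\G)>0$ such that every isoperimetric set $E$ in an open subset of $\G$ satisfies
\[ P(E;\Sing E)=0,\qquad \dim\Sing E\leq Q-1-\sigma. \]
If $\G$ is not hypergenerated, there is a perimeter minimiser in $B_1$ whose boundary is nonempty and nowhere a $C^1$ hypersurface.
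\end{theorem}

The main step is that flatness implies smoothness. This holds on an arbitrary group.

\begin{theorem}\label{thm2}
Let $\nu$ be generating. There are $\eps>0$ and $M\in\mathbb N$ such that if $E$ is isoperimetric in $B_1$, $\|V\|_{C^M(B_1)}\leq\eps$, and
\begin{equation}\label{flat}
\{\langle x,\nu\rangle<-\eps\}\subset E\subset\{\langle x,\nu\rangle\leq\eps\}\quad\text{in }B_1,
\end{equation}
then every point of $\partial E\cap B_{1/2}$ is regular.
\end{theorem}

We show in \S\ref{S32} that this fails for every $\nu$ which is not generating. On the Heisenberg groups we can say more about the singular set, although no monotonicity formula is available. The following bound is the counterpart of that of \cite{SSA77} for anisotropic integrands.

\begin{theorem}\label{thm3}
Let $E$ be isoperimetric in an open subset of $\bbH^n$, $n\geq2$, so that $Q=2n+2$. Then $E$ has locally finite euclidean perimeter there, and
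\[ \dim\Sing E\leq Q-4+\frac2{n+1}<Q-3. \]
\end{theorem}

We do not claim that this bound is optimal, but on $\bbH^2$ it cannot be lowered below $Q-4$. In the sequel $f\lesssim g$ means $f\leq Cg$. In \S\S\ref{S22}--\ref{S24}, constants depend only on $\G$, $\nu$ and an integer $k$ fixed there.

\section{Proof of main results}

The difficulty is to find competitors. A general diffeomorphism does not preserve finiteness of the perimeter. Nor can one interpolate between two graphs, since the area of a graph involves a nonlinear gradient of Burgers type. We therefore prove Theorem \ref{thm2} using only unions and intersections of $E$ with smooth sets.

Our proof follows the improvement of flatness scheme of Savin \cite{Sav07}. The Harnack inequality it requires comes in \cite{Sav07} from an Alexandrov-Bakelman-Pucci estimate. Here it comes from De Giorgi's iteration \cite{DG57}, applied to the slices of $E$ by a smooth foliation. Isoperimetry on flat slices was used for the height estimate of \cite{MV15}. We allow curved slices, which lets us improve flatness to every order, and euclidean smoothness then follows without any Schauder theory.

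We use freely the standard theory of $BV$ functions in this setting \cite{FSSC96,GN96}: compactness, lower semicontinuity, smooth approximation, the coarea formula, the global and relative isoperimetric inequalities, and the inequalities
\begin{gather}
P_\mu(F\cup G)+P_\mu(F\cap G)\leq P_\mu(F)+P_\mu(G),\label{submod}\\
|\nabla(\chi u+(1-\chi)v)|\leq\chi|\nabla u|+(1-\chi)|\nabla v|+|u-v||\nabla\chi|,\label{leibniz}
\end{gather}
where $0\leq\chi\leq1$ is Lipschitz.

\subsection{Density estimates and blowups}

We say $E$ is \emph{$(\lambda,\kappa)$-minimal} in an open set $U$ if
\begin{equation}\label{minimal}
P_\mu(E)-\lambda\mu(E)\leq P_\mu(F)-\lambda\mu(F)+\kappa\mu(E\triangle F)\quad\text{whenever }E\triangle F\Subset U.
\end{equation}
By the coarea formula, $\one_F$ may be replaced here by a function with values in $[0,1]$. The first lemma adapts an argument of \cite{GMT83}, see also \cite{APPV23}.

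\begin{lemma}\label{lem:almost}
An isoperimetric set $E$ is $(0,\kappa)$-minimal, for some $\kappa$, in a neighbourhood of each $\xi_0\in\partial E$.
\end{lemma}

\begin{proof}
Fix a ball $B\Subset\Omega$ centred at $\xi_0$. Let $K$ minimise $P(K)-\Lambda|K|$ among subsets of $B_1$, with $\Lambda$ so large that $|K|>0$. Then $K'=\xi\,\delta_rK$ minimises $P-\Lambda r^{-1}|\cdot|$ among its own subsets. Suppose $K'\Subset B$ and $r\leq1$. We compare $\one_{K'}$ with $\chi\one_{K'\cap F}+(1-\chi)\one_{K'}$, where $\chi$ is a small multiple of $e^{-V}$. By \eqref{leibniz} and \eqref{submod},
\begin{equation}\label{deform}
P_\mu(F\cup K')-P_\mu(F)\leq P_\mu(K')-P_\mu(K'\cap F)\leq Cr^{-1}\mu(K'\setminus F).
\end{equation}

We claim that every $\xi_1\in B$ at which $E$ has density zero is an exterior point. Choose a path in $B\setminus\{\xi_1\}$ from a point of density one to a point of density zero. Fix a large $A$, and for small $v>0$ let $r=Av^{1/Q}$. As $\xi$ follows the path, $\mu(K'\setminus E)$ passes continuously from $o(v)$ to more than $v$. By \eqref{deform}, we can thus add volume $v$ away from $\xi_1$ at a cost of at most $CA^{-1}v^{1-1/Q}$. We use this to compensate for the removal of $E\cap B_t(\xi_1)$, whose volume we call $v(t)$. For almost every small $t$ we obtain
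\[ v^{1-1/Q}\lesssim P_\mu(E\cap B_t(\xi_1))\leq2v'+CA^{-1}v^{1-1/Q}. \]
If $v(t)>0$ for all $t$, this gives $v(t)\gtrsim t^Q$, a contradiction. This proves the claim. Passing to the complement, points of density one are interior.

Now fix a small $r$ and slide $K'$ along a path in $B\setminus\{\xi_0\}$ joining an interior point to an exterior point. By \eqref{deform} and its analogue for complements,volume $v$ can be added or removed away from $\xi_0$ at cost $Cv$, for every small $v$. This restores the volume of any competitor supported near $\xi_0$.
\end{proof}

The usual consequences follow. If $E$ is $(0,\kappa)$-minimal in $B_{2r}(\xi)$, $\xi\in\partial E$, and $\kappa r$ and the oscillation of $V$ there are small, then comparison with $E\setminus B_t(\xi)$ and $E\cup B_t(\xi)$ gives
\begin{equation}\label{density}
\min\{|E\cap B_r(\xi)|,|B_r(\xi)\setminus E|\}\gtrsim r^Q,\qquad r^{Q-1}\lesssim P(E;B_r(\xi))\lesssim r^{Q-1},
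\end{equation}
with constants depending only on $\G$. We call $(E_j)$ a \emph{blowup sequence} if $E_j$ is isoperimetric and $(0,\kappa_j)$-minimal in $B_{R_j}$ for a potential $V_j$, where $R_j\to\infty$, $\kappa_j\to0$ and $V_j\to0$ in $C^\infty_{\rm loc}$. Since adding a constant to $V$ changes nothing, $\delta_{1/r_j}(\xi_j^{-1}E)$ is such a sequence when $r_j\to0$ and $\xi_j$ stays in a compact subset of $\partial E$.

Every blowup sequence subconverges in $L^1_{\rm loc}$. The limit $E_\infty$ is a perimeter minimiser, as one sees by gluing competitors with \eqref{leibniz}. By \eqref{density}, each compact subset of the interior or exterior of $E_\infty$ eventually lies in that of $E_j$.

\subsection{Graphs and slices}\label{S22}

From now on $\nu=X_1$ is generating. The subalgebra generated by $X_2,\dots,X_\ell$ contains $\g_2$, so it is invariant under $\operatorname{ad}X_1$. It is therefore the Lie algebra of $\W=\{x_1=0\}$. Thus $\W\cong\R^m$ is itself stratified, with hypoelliptic sublaplacian $\Delta_\W=\sum_{i\geq2}X_i^2$.

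We write points of $\G$ as $w\exp(sX_1)$, with $w\in\W$ and $s=x_1$. In these coordinates Haar measure is $dw\,ds$ and $X_1=\partial_s$. For $i\geq2$, the field $X_i$ acts on $w$ alone, as the left invariant field $X_i^s=e^{s\operatorname{ad}X_1}X_i$. Let $D_r\subset\W$ be the euclidean ball of radius $r$ about the origin, and let $\cC=D_1\times(-1,1)$.

For a smooth function $\psi$ on $D_1$, put
\[ \nu_\psi=\frac{\nabla(s-\psi)}{|\nabla(s-\psi)|},\qquad H_\psi=e^V\dv(e^{-V}\nu_\psi),\qquad \cM(\psi)(w)=H_\psi(w,\psi(w)). \]
Here $|\nabla(s-\psi)|\geq1$. The functions $\nu_\psi$ and $H_\psi$ are defined on $\cC$, and are unchanged when a constant is added to $\psi$. At $\psi=0$ and $V=0$, the linearisation of $\cM$ in $\psi$ is $-\Delta_\W$.

By the divergence theorem, $G=\{s<\psi\}$ locally minimises $F\mapsto P_\mu(F)-\int_FH_\psi\,d\mu$. Hence \eqref{submod} gives
\begin{equation}\label{calibration}
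P_\mu(F\cup G)\leq P_\mu(F)+\int_{G\setminus F}H_\psi\,d\mu,\qquad P_\mu(F\cap G)\leq P_\mu(F)-\int_{F\setminus G}H_\psi\,d\mu
\end{equation}
in any open set in which $G\setminus F$, respectively $F\setminus G$, is relatively compact. We say $E$ is \emph{$\eps$-close} to $\psi$ over $U\subset D_1$ if
\[ \{s<\psi-\eps\}\subset E\subset\{s\leq\psi+\eps\}\quad\text{in }U\times(-1,1). \]

We need isoperimetric inequalities on $\W$ which are stable under perturbation of the vector fields. The exponent does not matter.

\begin{lemma}\label{lem:slices}
There are $k_0\geq2$ and $\gamma>0$ with the following property. Let $Y_2,\dots,Y_\ell$ be smooth vector fields sufficiently close to $X_2,\dots,X_\ell$ in $C^{k_0}(D_1)$, and write $P_Y(A;U)=\sum_i|Y_i\one_A|(U)$. Then for measurable $A\subset D_1$ and $0<r<R\leq1/2$,
\begin{gather}
\min\{|A\cap D_{1/4}|,|D_{1/4}\setminus A|\}\lesssim P_Y(A;D_{1/3}),\label{poincare}\\
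|A\cap D_r|\lesssim|A\cap D_R|^\gamma\left(P_Y(A;D_R)+\frac{|A\cap D_R|}{R-r}\right).\label{sobolev}
\end{gather}
\end{lemma}

\begin{proof}
Choose brackets $X_{I_1},\dots,X_{I_m}$ of $X_2,\dots,X_\ell$ which form a frame on $\W$. The corresponding brackets $Y_{I_i}$ then form a uniformly nondegenerate frame. We use the approximate exponentials of \cite{NSW85}. For a bracket $Y_I$ of length $l\leq\iota$, the corresponding iterated commutator of the flows $\exp(\pm\tau Y_i)$ is a map
\[ w\mapsto w+\tau^lY_I(w)+\tau^{l+1}R_I(\tau,w), \]
with $R_I$ uniformly bounded in $C^1$ if $k_0$ is large. Let $\Phi_I(t)$ be this map at $\tau=|t|^{1/l}$ if $t\geq0$, and its inverse if $t<0$. Then $\Phi(t,w)=\Phi_{I_1}(t_1)\cdots\Phi_{I_m}(t_m)w$ is $C^1$, and $\partial_{t_i}\Phi=Y_{I_i}(w)+O(|t|^{1/\iota})$.

By the inverse function theorem, for small $h$ the map $\Phi(\cdot,w)$ covers $\{|w'-w|<h\}$ from $\{|t|<Ch\}$, with bounded Jacobian. Each flow $\exp(\tau Y_i)$ has bounded Jacobian, and changes $\one_A$ in $L^1$ by at most $C|\tau|$ times the mass of $|Y_i\one_A|$ on the region swept out. Telescoping,
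\begin{equation}\label{nikolskii}
h^{-m}\int_{D_r}\int_{|w'-w|<h}|\one_A(w')-\one_A(w)|\,dw'dw\lesssim h^{1/\iota}P_Y(A;D_{r+Ch^{1/\iota}}).
\end{equation}

For \eqref{poincare}, fix a small $h$ and divide the segment between any two points of $D_{1/4}$ into a fixed number of equal pieces shorter than $h$. For \eqref{sobolev}, let $\gamma=1/(m\iota)$ and choose $h$ with $|D_h|=2|A\cap D_R|$. If $h^{1/\iota}$ is less than a small multiple of $R-r$, the left side of \eqref{nikolskii} is at least a multiple of $|A\cap D_r|$, and we are done. Otherwise $R-r\lesssim|A\cap D_R|^\gamma$ and \eqref{sobolev} is trivial.
\end{proof}

We fix $k\geq k_0$, and say \emph{the data are $\eta$-small} if $\|\psi\|_{C^{k+3}(D_1)}+\|V\|_{C^{k+3}(\cC)}+\eps\leq\eta$.

\subsection{Decay of oscillation}

\begin{lemma}\label{lem:osc}
There are $\eta_0,c_0\in(0,1/2)$ with the following property. Suppose the data are $\eta_0$-small and $E$ is $\eps$-close to $\psi$ over $D_1$. Suppose that in the strip $S=\{w\in D_1,\ |s-\psi|<3\eps\}$ the set $E$ is $(\lambda,\kappa)$-minimal and $|H_\psi-\lambda|\leq\kappa$, where $\kappa\leq\eta_0\eps$. Then over $D_{1/8}$ the set $E$ is $(1-c_0)\eps$-close to one of $\psi\pm c_0\eps$.
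\end{lemma}

\begin{proof}
Write $f=(s-\psi)/\eps$ and $P=P(E;\cdot)$, and put
\[ E_a=\{w:(w,\psi(w)+\eps a)\in E\},\qquad\Theta(a,r)=\int_a^1|E_b\cap D_r|\,db. \]
In the coordinates $(w,f)$, the horizontal field $Y_i=X_i+(X_i\psi)X_1$, $i\geq2$, has no $\partial_f$ component. On $\{f=a\}$ it equals $X_i^{\psi(w)+\eps a}$, so Lemma \ref{lem:slices} applies on each slice. Since $Y_i\perp\nu_\psi$, we have $|Y_i\one_E|\lesssim|\nu_E-\nu_\psi|P$. Slicing gives, for each open interval $I\subset(-3,3)$,
\begin{equation}\label{slicing}
\int_IP_Y(E_a;D_r)\,da\lesssim\frac1\eps\int_{\{w\in D_r,\,f\in I\}}|\nu_E-\nu_\psi|\,dP.
\end{equation}
The first two steps use only the upper inclusion $E\subset\{f\leq1\}$, and require only $\kappa\leq\eps$.

\emph{Step 1: a Caccioppoli inequality.} Let $\varphi\geq0$ be bounded and Lipschitz, with $E\cap\{\varphi>0\}\Subset S$. Use $(1-\varphi/\sup\varphi)\one_E$ as a competitor in \eqref{minimal}. By \eqref{leibniz},
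\begin{equation}\label{cacc1}
\int\varphi\,dP_\mu\leq\int_E\big(|\nabla\varphi|+(\lambda+\kappa)\varphi\big)d\mu.
\end{equation}
Subtracting the identity $\int\varphi\langle\nu_E,\nu_\psi\rangle dP_\mu=\int_E(\langle\nabla\varphi,\nu_\psi\rangle+H_\psi\varphi)d\mu$, we find
\begin{equation}\label{cacc2}
\frac12\int\varphi|\nu_E-\nu_\psi|^2dP_\mu\leq\int_E\big(|\nabla\varphi|-\langle\nabla\varphi,\nu_\psi\rangle+2\kappa\varphi\big)d\mu.
\end{equation}

Let $-2\leq a<b<1$ and $0<r<R\leq1/2$. Choose $\chi(w)\geq0$ equal to $0$ on $D_r$ and to $3$ outside $D_R$, with $|\nabla\chi|\lesssim(R-r)^{-1}$. Take $\varphi=\eps(f-a-\chi)_+$, so that $|E\cap\{\varphi>0\}|\leq\eps\Theta(a,R)$. The inequality $2|v||v'|\leq|v|^2+|v'|^2$, with $v=\nabla(s-\psi)$ and $v'=v-\eps\nabla\chi$, shows that
\[ |\nabla\varphi|-\langle\nabla\varphi,\nu_\psi\rangle\leq\tfrac12\eps^2|\nabla\chi|^2. \]
Moreover $|\lambda|\lesssim1$, $\varphi\leq3\eps$ on $E$, and $\varphi\geq\eps(b-a)$ on $\Gamma(b,r)=\{w\in D_r,\ f>b\}$. Hence \eqref{cacc1} and \eqref{cacc2} give
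\begin{equation}\label{cacc}
P(\Gamma(b,r))+\frac1{\eps^2}\int_{\Gamma(b,r)}|\nu_E-\nu_\psi|^2dP\lesssim\frac{\Theta(a,R)}{(b-a)(R-r)^2}=:\Xi.
\end{equation}

\emph{Step 2: small slices vanish higher up.} Apply \eqref{cacc} with $r'=(r+R)/2$ in place of $r$. Since $|\partial_s\one_E|\leq P$ and the slices above level $1$ are empty, $|E_c\cap D_{r'}|\lesssim\Xi$ for almost every $c>b$. By \eqref{slicing} and Cauchy-Schwarz, $\int_b^1P_Y(E_c;D_{r'})dc\lesssim\Xi$. Integrating \eqref{sobolev} over $c\in(b,1)$ therefore gives $\Theta(b,r)\lesssim\Xi^{1+\gamma}$.

The numbers $\Theta_i=\Theta(\frac12-2^{-i-1},\frac18+2^{-i-3})$ thus satisfy $\Theta_{i+1}\leq C^{i+1}\Theta_i^{1+\gamma}$, and they tend to zero if $\Theta_0$ is small. That is, for some $c_1>0$,
\begin{equation}\label{degiorgi}
\Theta(0,1/4)\leq c_1\quad\Longrightarrow\quad E\subset\{f\leq1/2\}\text{ over }D_{1/8}.
\end{equation}

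\emph{Step 3: some slice is small.} Now use both inclusions. By \eqref{cacc} with $a=-2$ and $b=-3/2$, the perimeter over $D_{1/3}$ is bounded, and the integral of $|\nu_E-\nu_\psi|^2$ there is $O(\eps^2)$. Where $\langle\nu_E,X_1\rangle<0$ we have $|\nu_E-\nu_\psi|\geq1/2$. So the positive part of $\partial_s\one_E$ has mass $O(\eps^2)$ over $D_{1/3}$, and
\begin{equation}\label{monotone}
|E_b\cap D_{1/4}|\leq|E_a\cap D_{1/4}|+C\eps^2\quad\text{for almost all }a<b.
\end{equation}
Consequently either almost every slice with $a>0$ fills at most two thirds of $D_{1/4}$, or almost every slice with $a<0$ fills at least one third. Replacing $E$ by its complement and $X_1$ by $-X_1$ exchanges the two cases, so we assume the first.

Let $K$ be a large integer, let $\eta_0\leq2^{-K-1}$, and put $a_i=1-2^{-i}$. For $i\leq K+1$, Steps 1 and 2 apply with $(\psi,\eps)$ replaced by $(\psi+a_i\eps,2^{-i}\eps)$. In particular,
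\[ \int_{\Gamma(a_i,1/3)}|\nu_E-\nu_\psi|^2dP\lesssim4^{-i}\eps^2. \]
For some $1\leq i\leq K$, the slab $\{w\in D_{1/3},\ a_i<f<a_{i+1}\}$ carries perimeter $O(1/K)$. By \eqref{slicing} and Cauchy-Schwarz, the average of $P_Y(E_a;D_{1/3})$ over $(a_i,a_{i+1})$ is then $O(K^{-1/2})$. From \eqref{poincare} and \eqref{monotone},
\[ |E_b\cap D_{1/4}|\lesssim K^{-1/2}+\eps^2\quad\text{for almost every }b>a_{K+1}. \]
For large $K$ we may therefore apply \eqref{degiorgi} to $(\psi+a_{K+1}\eps,2^{-K-1}\eps)$. It gives $E\subset\{f\leq a_{K+2}\}$ over $D_{1/8}$, which is the lemma with $c_0=2^{-K-3}$.
\end{proof}

We next linearise the problem. No Lagrange multiplier for the volume constraint is available in advance, and it appears instead as a constant in the limit equation.

\begin{lemma}\label{lem:linear}
Let $E_j$ be isoperimetric in $\cC$ for $V_j$, and $\eps_j$-close to $\psi_j$ over $D_1$. Suppose the data are $\eta_j$-small with $\eta_j\to0$, and $\sup|\cM(\psi_j)-\lambda_j|=o(\eps_j)$ for some constants $\lambda_j$. Then along a subsequence $E_j$ is $o(\eps_j)$-close to $\psi_j+\eps_ju$ over $D_{1/2}$, where $u\in C^\infty(D_1)$, $|u|\leq1$, and $\Delta_\W u=c$ is a constant with $|c|\lesssim1$.
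\end{lemma}

\begin{proof}
Since $H_{\psi_j}\to0$ in $C^1(\cC)$, for each fixed $A$ we have
\begin{equation}\label{expansion}
H_{\psi_j+\eps_jv}=\lambda_j-\eps_j\Delta_\W v+o(\eps_j)\quad\text{on }\{|s-\psi_j|\leq A\eps_j\},
\end{equation}
uniformly for $v$ bounded in $C^2$.

We first show that $E_j$ is $(\lambda_j,C\eps_j)$-minimal in the strip $S_j=\{|s-\psi_j|<3\eps_j\}$. Let $F\triangle E_j\Subset S_j$ and suppose $\mu(F)<\mu(E_j)$. Fix a nonnegative $v\in C_c^\infty(D_1)$ with large integral, and consider
\[ F_a=F\cup\{s<\psi_j+\eps_j(av-4)\},\qquad0\leq a\leq1. \]
Then $F_a\triangle E_j\Subset\cC$, $F_0=F$ and $\mu(F_1)>\mu(E_j)$. So some $F_a$ has the volume of $E_j$. By \eqref{calibration} and \eqref{expansion},
\[ P_\mu(E_j)\leq P_\mu(F_a)\leq P_\mu(F)+(\lambda_j+C\eps_j)(\mu(E_j)-\mu(F)), \]
as required. The case $\mu(F)>\mu(E_j)$ is symmetric.

Fix $w_0\in D_1$, translate by $w_0^{-1}$, and dilate by $1/r$. This divides heights by $r$, and multiplies $\lambda$, $\kappa$ and $H_\psi$ by $r$. If $r$ is small, Lemma \ref{lem:osc} thus applies for all large $j$. It can be applied again at the scales $r/8,r/8^2,\dots$ any fixed number of times, provided $j$ is large. Indeed the strips are nested, the ratio $\kappa/\eps$ decreases, and the rescaled data still tend to zero.

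It follows that for each $\tau>0$ there is a neighbourhood of $w_0$ over which, for large $j$, the set $E_j$ is $\tau\eps_j$-close to $\psi_j$ plus a constant. By the Arzel\`a-Ascoli argument, there is a continuous $u$ with $|u|\leq1$ such that, along a subsequence, $E_j$ is $o(\eps_j)$-close to $\psi_j+\eps_ju$ over each $D_R$, $R<1$.

Suppose smooth functions $v_1$ and $v_2$ touch $u$ locally from above at $w_1$ and from below at $w_2$ respectively. We claim
\begin{equation}\label{twopoint}
\Delta_\W v_2(w_2)\leq\Delta_\W v_1(w_1).
\end{equation}
If not, then $w_1\neq w_2$, and we may assume both contacts are strict. Choose small disjoint balls $U_i$ about $w_i$ with $\sup_{U_1}\Delta_\W v_1<\inf_{U_2}\Delta_\W v_2$. Over $U_1$, remove from $E_j$ everything above the graph of $\psi_j+\eps_j(v_1-b_1)$. Over $U_2$, add everything below the graph of $\psi_j+\eps_j(v_2+b_2)$.

For a small fixed $b>0$, all $|b_i|\leq b$ and all large $j$, these changes are compactly supported. Their volumes depend continuously on $b_i$, vanish at $b_i=-b$, and are positive at $b_i=b$. We can therefore make them equal to the same $\omega>0$. By \eqref{calibration} and \eqref{expansion}, the perimeter then changes by at most
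\[ \eps_j\omega\Big(\sup_{U_1}\Delta_\W v_1-\inf_{U_2}\Delta_\W v_2+o(1)\Big)<0, \]
a contradiction.

Let $c$ be a number lying between the two sides of \eqref{twopoint} for all choices of $v_1$ and $v_2$. Since $u$ is touched by $\pm12|w|^2$ plus constants, $|c|\lesssim1$. Thus $u_0=u-cx_2^2/2$ is $\Delta_\W$-harmonic in the viscosity sense. Each point lies in a small domain on which the Dirichlet problem is solvable \cite{Bon69}. Let $h$ be the solution with boundary values $u_0$. For $\tau>0$, the functions $\pm(u_0-h)+\tau x_2^2$ have no interior maximum. Hence $u_0=h$, which is smooth.
\end{proof}

\subsection{Improvement of flatness}\label{S24}

Let $\mathcal P_k$ be the space of polynomials on $\W$ of homogeneous degree at most $k$. Let $T_kv$ be the part of the Taylor series of $v$ at $0$ which lies in $\mathcal P_k$. By homogeneity, $\Delta_\W T_k=T_{k-2}\Delta_\W$. Since $\Delta_\W$ is locally solvable in $C^\infty$ \cite{Bon69}, it maps $\mathcal P_k$ onto $\mathcal P_{k-2}$.

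\begin{proposition}\label{prop:improve}
There are $\theta,\tau,\eta\in(0,1/2)$ with the following property. Suppose the data are $\eta$-small, $E$ is isoperimetric in $\cC$, and for some constant $\lambda$,
\begin{equation}\label{hypothesis}
E\text{ is }\eps\text{-close to }\psi\text{ over }D_1,\qquad\|\cM(\psi)-\lambda\|_{C^k(D_1)}\leq\tau\eps.
\end{equation}
Then there is $\pi\in\mathcal P_k$ with $\|\pi\|\lesssim1$ such that \eqref{hypothesis} holds, with a new constant $\lambda'$, for
\[ E'=\delta_{1/\theta}E,\qquad V'=V\circ\delta_\theta,\qquad\psi'=\theta^{-1}(\psi+\eps\pi)\circ\delta_\theta,\qquad\eps'=\theta^{k-1/2}\eps. \]
\end{proposition}

\begin{proof}
We choose $\theta$, $\tau$ and $\eta$ in this order. Put $e=\theta^{k+1/2}/3$. By Lemma \ref{lem:linear} and contradiction, if $\tau$ and $\eta$ are small then $E$ is $e\eps$-close to $\psi+\eps u$ over $D_{1/2}$, with $u$ and $c$ as in that lemma. By hypoellipticity, $u$ is uniformly bounded in $C^{k+1}(D_{1/2})$. So $|u-T_ku|\leq C\theta^{k+1}\leq e$ on $\delta_\theta D_1$ for small $\theta$.

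Write $\mathcal R=\cM(\psi)-\lambda$. Choose $\pi_1\in\mathcal P_k$ with $\eps\Delta_\W\pi_1=T_{k-2}\mathcal R$ and $\sup_{D_1}|\pi_1|\leq C\tau\leq e$. Let $\pi=T_ku+\pi_1$. Then $E$ is $3e\eps$-close to $\psi+\eps\pi$ over $\delta_\theta D_1$, which gives the first half of \eqref{hypothesis}.

Since $\Delta_\W T_ku=c$, linearising $\cM$ gives
\[ \cM(\psi+\eps\pi)-(\lambda-\eps c)=\mathcal R-T_{k-2}\mathcal R+O(\eta\eps)\quad\text{in }C^k(D_1). \]
Rescaling composes this with $\delta_\theta$ and multiplies it by $\theta$. By Taylor's theorem, $\|(\mathcal R-T_{k-2}\mathcal R)\circ\delta_\theta\|_{C^k}\lesssim\theta^{k-1}\|\mathcal R\|_{C^k}$. With $\lambda'=\theta(\lambda-\eps c)$, the new error is therefore at most $C\theta^k\tau\eps+C\eta\eps\leq\tau\eps'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $l\geq1$ and let $k=\max\{k_0,(l+1)\iota\}$ and $M=k+3$. We first prove $C^l$ regularity, with $\eps$ depending on $l$. Choose $r$ such that $\xi\,\delta_r\cC\Subset B_1$ for all $\xi\in B_{1/2}$, and fix a small $\eps_0$. Let $\xi\in\partial E\cap B_{1/2}$. If $\eps$ is small in terms of $\eps_0$, then $\delta_{1/r}(\xi^{-1}E)$ satisfies \eqref{hypothesis} with $\psi=0$, $\lambda=0$ and closeness $\eps_0$.

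We iterate Proposition \ref{prop:improve}, obtaining $\psi_i,\pi_i\in\mathcal P_k$ and $\eps_i=\theta^{i(k-1/2)}\eps_0$. Since the origin is a boundary point, $|\psi_i(0)|\leq\eps_i$. The other coefficients of $\psi_i$ are not increased by rescaling, so they are $O(\sum\eps_i)=O(\eps_0)$. The data therefore stay $\eta$-small, and the iteration continues indefinitely.

The polynomials $\theta^i\psi_i\circ\delta_{\theta^{-i}}$ have increments $\eps_0\theta^{i(k+1/2)}\pi_i\circ\delta_{\theta^{-i}}$. They converge to some $\Psi\in\mathcal P_k$ with $\|\Psi\|\lesssim\eps_0$, and differ from it by $O(\theta^{ik})$ on $\delta_{\theta^i}D_1$. Hence $|s-\Psi(w)|\lesssim\theta^{ik}$ at boundary points in $\delta_{\theta^i}\cC$.

Now undo the translation and dilation. The function $r(s-\Psi(w))$ becomes a polynomial whose $X_1$ derivative is $1$. It is therefore of the form $s-f_\xi(w)$, where $f_\xi$ has bounded degree and coefficients $O(\eps_0)$. Since $d(\xi,\xi')\lesssim|\xi-\xi'|^{1/\iota}$ on $B_1$, we have uniformly in $\xi$
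\begin{equation}\label{pointwise}
|s'-f_\xi(w')|\lesssim d(\xi,\xi')^k\lesssim|\xi-\xi'|^{l+1},\qquad\xi'=(w',s')\in\partial E.
\end{equation}

As $l\geq1$, nearby points $(w,s)$ and $(w',s')$ of $\partial E\cap B_{1/2}$ satisfy $|s-s'|\lesssim|w-w'|$. On the other hand, every $X_1$-segment of the cylinder $\xi\,\delta_{r\theta^i}\cC$ runs from the interior of $E$ to its exterior, and so meets $\partial E$. Thus $\partial E$ is locally a Lipschitz graph $s=f(w)$. By \eqref{pointwise}, $f$ is approximated about each point $w$ by a polynomial of degree $l$, with uniform error $O(|w'-w|^{l+1})$. By Campanato's characterisation of H\"older spaces \cite{Cam64}, $f\in C^l$.

There are no characteristic points, since $X_1(s-f)=1$. The normal $\nu_E(\xi)$ is that of the graph of $f_\xi$, so it is within $O(\eps_0)$ of $\nu$. It is therefore generating, this being an open condition.

Finally, let $\eps$ and $M$ be those for $l=1$. At each $\xi\in\partial E\cap B_{1/2}$ the boundary is $C^1$ and noncharacteristic. So for small $r$ the set $\delta_{1/r}(\xi^{-1}E)$ is arbitrarily flat in the generating direction $\nu_E(\xi)$, and its potential, less a constant, is arbitrarily small in any $C^M$ norm. The argument above then applies at $\xi$ for every $l$.
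\end{proof}

\subsection{The singular set}

Assume now that $\G$ is hypergenerated. Theorem \ref{thm2} implies that for a convergent blowup sequence,
\begin{equation}\label{usc}
\xi_j\in\Sing E_j,\quad\xi_j\to\xi\quad\Longrightarrow\quad\xi\in\Sing E_\infty.
\end{equation}
Indeed $\xi\in\partial E_\infty$ by \eqref{density}. If $\xi$ were regular, then $E_\infty$, and hence $E_j$ for large $j$, would be as flat as we like in a fixed small ball about $\xi$.

\begin{proof}[Proof of Theorem \ref{thm1} for hypergenerated groups]
By the main theorem of \cite{AKL09}, on any stratified Lie group a set of locally finite perimeter has, at almost every point for its perimeter measure, some blowup equal to a halfspace $\{\langle x,\nu\rangle<0\}$. By \eqref{density} and Theorem \ref{thm2}, such a point of an isoperimetric set is regular. Hence $P(E;\Sing E)=0$.

Next, there is $c=c(\G)>0$ with the following property. For $\xi$ in a compact subset of $\partial E$ and all small $r$, the ball $B_{r/2}(\xi)$ contains a ball $B_{cr}(\xi')$, $\xi'\in\partial E$, which misses $\Sing E$. Otherwise we could find a blowup sequence with $0\in\partial E_j$ for which this fails at $\xi=0$, $r=1$ with $c=1/j$. The limit has a regular point in $B_{1/4}$, by \eqref{density} and the previous paragraph. That point is a limit of points of $\partial E_j$, which contradicts \eqref{usc}.

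Let $K\subset\Sing E$ be compact, let $K_r$ be its $r$-neighbourhood, and let $J(r)$ be the size of a maximal $r$-separated subset of $K$. By \eqref{density} and the property just proved,
\[ P(E;K_r)\lesssim J(r)r^{Q-1}\lesssim P(E;K_r\setminus K_{cr/2}) \]
for small $r$, with constants depending only on $\G$. Iterating gives $P(E;K_r)=O(r^\sigma)$ for some $\sigma=\sigma(\G)\in(0,1)$. Thus $J(r)=O(r^{\sigma+1-Q})$, and $\dim K\leq Q-1-\sigma$.
\end{proof}

\section{Examples}

\subsection{Hypergenerated groups and exponential power measures}\label{S31}

A vector $\nu$ fails to be generating exactly when, for some nonzero $\lambda\in\g_2^*$, the skew form $\lambda([\cdot,\cdot])$ on $\g_1$ vanishes on $\nu^\perp$. A nonzero skew form vanishes on a hyperplane exactly when it has rank two. Such a form defines a graded homomorphism onto $\bbH^1$, and conversely. So $\G$ is hypergenerated if and only if all these forms have rank at least four.

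This is the case for $\bbH^n$ and the anisotropic Heisenberg groups when $n\geq2$, and for all M\'etivier groups other than $\bbH^1$. It is also the case for the complexification of any stratified Lie group, since the real part of a nonzero complex skew form has rank at least four. The class is closed under products, including with $\R$.

\begin{corollary}
Let $\G$ be hypergenerated, let $N$ be a homogeneous norm smooth away from the origin, and let $d\mu=Z^{-1}e^{-N^p}d\xi$, $p>0$, be a probability measure. For each $t\in(0,1)$, the infimum of $P_\mu(E)$ over sets with $\mu(E)=t$ is attained. The boundary of every minimiser is a $C^\infty$ noncharacteristic hypersurface outside a closed set of dimension at most $Q-1-\sigma$. The same regularity holds for the isoperimetric sets of Haar measure.
\end{corollary}

\begin{proof}
A minimising sequence subconverges in $L^1_{\rm loc}$, and hence in $L^1(\mu)$ since $\mu$ is finite. Its limit is a minimiser. Apply Theorem \ref{thm1} in $\G\setminus\{0\}$.
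\end{proof}

\subsection{Groups with a quotient $\bbH^1$}\label{S32}

The following construction completes the proof of Theorem \ref{thm1}. It uses sets with locally constant normal, which are known to be flexible on such groups \cite{LNPV25}.

\begin{proposition}
If $\nu$ is not generating, then for every $\eps>0$ there is a perimeter minimiser $E$ in $B_1$ which satisfies \eqref{flat}, has $0\in\partial E$, and whose boundary is nowhere $C^1$.
\end{proposition}

\begin{proof}
Let $X_1=\nu$, and take $\lambda\neq0$ in $\g_2^*$ vanishing on $[\nu^\perp,\nu^\perp]$. Let $t$ be $\lambda$ applied to the second layer component of $\xi$, and let $y=\lambda([X_1,x])$. Choose $K>\sup_{B_1}|y|$ and put $\vartheta=t-\frac12x_1y-Kx_1$. Since $X_it=\frac12\lambda([x,X_i])$, in $B_1$ we have
\[ X_1\vartheta=-(y+K)<0,\qquad X_i\vartheta=0\quad(i\geq2). \]
Let $h:\R\to[-\eps,\eps]$ be Lipschitz and nondecreasing, with $h(0)=0$ and a dense set of corners. Let $E=\{x_1<h(\vartheta)\}$. Approximating $h$ by smooth nondecreasing functions shows that $X_1\one_E\leq0$ and $X_i\one_E=0$ for $i\geq2$. Hence $\nu_E=X_1$, and $E$ is a minimiser because $X_1$ is a divergence free unit field. Finally, $(\vartheta,x_1):\G\to\R^2$ is a submersion and $\partial E$ is the preimage of the graph of $h$, so it is nowhere $C^1$.
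\end{proof}

\begin{remark}
These sets have continuous horizontal normal. They do not exclude partial regularity in the weaker intrinsic $C^1$ sense on such groups, a question we leave open.
\end{remark}

\subsection{The Heisenberg groups}

On $\bbH^n=\R^n_x\times\R^n_y\times\R_t$, let $X_i=\partial_{x_i}-y_i\partial_t$ and $Y_i=\partial_{y_i}+x_i\partial_t$. Theorem \ref{thm3} follows from an estimate in the missing direction. Its proof uses the second variation for penalised Riemannian approximations. Penalised approximations of the perimeter were also used in \cite{CKL26b}.

\begin{proposition}\label{prop:vertical}
Let $E$ be isoperimetric in $\Omega\subset\bbH^n$, $n\geq2$. Then $\partial_t\one_E=bP(E;\cdot)$, where $b\in L^q_{\rm loc}(P(E;\cdot))$ for every $q<(3n+1)/(n+1)$.
\end{proposition}

\begin{proof}
\emph{Step 1: approximation.} Fix $\xi_0\in\partial E$. By Theorem \ref{thm1} there is a regular point other than $\xi_0$. Smooth deformations near it change the volume by any small $v$, and the perimeter by at most $\lambda v+\Lambda v^2$, for some constants $\lambda$ and $\Lambda\geq0$. Let $h$ be a smooth function with $h>\lambda$ in the interior of $E$ and $h<\lambda$ in its exterior. Let $B\Subset B'$ be small balls about $\xi_0$ with $P(E;\partial B')=0$. Since $|\partial E|=0$ by \eqref{density}, $E$ is the unique minimiser of
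\[ \mathcal F(F)=P_\mu(F;B')-\int_{F\cap B'}h\,d\mu+\Lambda\big(\mu(F\cap B)-\mu(E\cap B)\big)^2 \]
among sets which agree with $E$ outside $B$.

For $\eps\leq1$, consider the metric in which $X_i$, $Y_i$ and $T=\eps\partial_t$ are orthonormal. Let $\mathcal F_\eps$ be $\mathcal F$ with $P_\mu(F;\cdot)$ replaced by $e^{-V}|(\nabla\one_F,T\one_F)|$, a constant multiple of the weighted Riemannian area. Choose smooth sets $E_j\to E$ in $L^1(B')$ with $\mathcal F(E_j)\to\mathcal F(E)$. Then choose $\eps_j\to0$ with $\mathcal F_{\eps_j}(E_j)\to\mathcal F(E)$.

Let $F_j$ minimise $\mathcal F_{\eps_j}$ among sets which agree with $E_j$ outside $B$, and let $\varsigma_j$ be its weighted area measure. By lower semicontinuity and uniqueness, $F_j\to E$ in $L^1(B')$ and $\varsigma_j\rightharpoonup P_\mu(E;\cdot)$, with bounded masses. By the Riemannian regularity theory \cite{Mor03}, $\partial F_j\cap B$ is a smooth hypersurface $\Sigma$ together with a closed set of euclidean dimension at most $2n-7$. We drop the index $j$, and our constants will not depend on it. In the next two steps, $\nabla$ is the gradient on $\Sigma$ and integrals are taken against $\varsigma$.

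\emph{Step 2: the Jacobi operator.} Let $JX_i=Y_i$, $JY_i=-X_i$ and $JT=0$. On left invariant fields, the Levi-Civita connection is
\[ \mathsf D_UU'=\eps^{-1}\big(\langle JU,U'\rangle T-\langle U,T\rangle JU'-\langle U',T\rangle JU\big). \]
Let $\n$ be the outer unit normal and $A=\mathsf D\n$ the shape operator. Put $\beta=\langle\n,\partial_t\rangle$ and $Z=J\n$. The tangent fields $Z$ and $T^\top$ are orthogonal, and both have squared length $1-\eps^2\beta^2$. The formula for $\mathsf D$ gives
\[ \eps\nabla\beta=AT^\top+\eps^{-1}Z,\qquad\mathsf D_UZ=JAU-\beta U,\qquad\Ric(\n,\n)=2n\beta^2-2\eps^{-2}|Z|^2. \]
In particular $\dv_\Sigma Z=-2n\beta$.

The function $\operatorname{tr}A-\n V-h$ is constant on $\Sigma$. Its linearisation under normal variations is $-L$, where
\[ L=\Delta_\Sigma-\nabla V\cdot\nabla+W,\qquad W=|A|^2+\Ric(\n,\n)+\mathsf D^2V(\n,\n)+\n h. \]
Since $\partial_t$ is a Killing field, $L\beta=\n\partial_tV+\partial_th$. This and the second variation of $\mathcal F_\eps$ give
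\begin{equation}\label{stability}
|L\beta|\leq C,\qquad\int fLf\leq2\Lambda\Big(\int f\Big)^2\leq C\int f^2\quad\text{for }f\in C_c^\infty(\Sigma).
\end{equation}
Write $\omega=(1+\beta^2)^{1/2}$. We have $\mathsf D^2V(\n,\n)=2\beta ZV+O(1)$. Expanding the inequality $|A+\eps^{-1}(T^\top\otimes Z+Z\otimes T^\top)|^2\geq0$ therefore gives a lower bound free of $\eps$,
\begin{equation}\label{potential}
W\geq-4Z\beta+(2n+2|Z|^2)\beta^2-C\omega.
\end{equation}

\emph{Step 3: the estimate.} Let $\zeta\in C_c^\infty(\Sigma)$ and $\mathcal E=\int\omega^2(\zeta^2+|\nabla\zeta|^2)$. Taking $f=\omega\zeta$ in \eqref{stability} gives $\int\zeta^2\omega L\omega\lesssim\mathcal E$. By \eqref{potential},
\[ \omega L\omega=\omega^{-2}|\nabla\beta|^2+W+\beta L\beta\geq\tfrac12\omega^{-2}|\nabla\beta|^2-C\omega^2, \]
and so
\begin{equation}\label{loggradient}
\int\zeta^2\omega^{-2}|\nabla\beta|^2\lesssim\mathcal E.
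\end{equation}

We may assume $q=1+\alpha$ with $1<\alpha<2n/(n+1)$, a range which is nonempty since $n\geq2$. The function $\beta\omega^{\alpha-3}$ of $\beta$ is bounded, with derivative $-(2-\alpha)\omega^{\alpha-3}+(3-\alpha)\omega^{\alpha-5}$. We multiply $L\beta$ by $\zeta^2\beta\omega^{\alpha-3}$ and integrate by parts. The terms containing $\nabla\zeta$ or $\omega^{\alpha-5}$ are controlled by \eqref{loggradient}. With \eqref{potential}, we obtain
\begin{equation}\label{tested}
\int\zeta^2\omega^{\alpha-3}\Big((2-\alpha)|\nabla\beta|^2-4\beta^2Z\beta+(2n+2|Z|^2)\beta^4\Big)\lesssim\mathcal E.
\end{equation}

Put $a=2n/\alpha>n+1$. The odd primitive $G(\beta)$ of $\beta^2\omega^{\alpha-3}$ satisfies $\beta G=\omega^q/\alpha+O(\omega)$. Integrating the divergence of $e^{-V}\zeta^2GZ$ gives
\[ \int\zeta^2\omega^{\alpha-3}\beta^2Z\beta=a\int\zeta^2\omega^q+O(\mathcal E). \]
Insert this and $|\nabla\beta|^2\geq2a\beta^2Z\beta-a^2|Z|^2\beta^4$ into \eqref{tested}. As $(2-\alpha)a^2=2a(a-n)>2$, the resulting coefficient of $\zeta^2\omega^q$ is least when $|Z|=1$. There it equals
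\[ 2a(a-n)-4a+2n+2=2(a-1)(a-n-1)>0. \]
Hence $\int\zeta^2\omega^q\lesssim\mathcal E$.

For fixed $j$, the function $\omega$ is bounded and the singular part of $\partial F_j$ has zero $2$-capacity, so this inequality extends to $\zeta\in C_c^\infty(B)$. Take $\zeta$ to be a high power of a cutoff equal to $1$ near $\xi_0$. Since $q>2$, Young's inequality gives $\int\zeta^2\omega^q\leq C$. Finally, $\partial_t\one_{F_j}=-\beta e^V\varsigma_j$. By H\"older's inequality and a passage to the limit, $|\int_E\partial_t\varphi\,d\xi|\lesssim\|\varphi\|_{L^{q'}(P(E;\cdot))}$ for smooth $\varphi$ supported near $\xi_0$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $X_i\one_E$, $Y_i\one_E$ and $\partial_t\one_E$ are Radon measures, $E$ has locally finite euclidean perimeter. For $2<q<(3n+1)/(n+1)$, H\"older's inequality and \eqref{density} give, for $\xi\in\partial E$ and small $r$,
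\[ \big(r^{2-Q}|\partial_t\one_E|(B_r(\xi))\big)^q\lesssim r^{q+1-Q}\int_{B_r(\xi)}|b|^qdP. \]
By the Vitali covering lemma, the right side tends to zero with $r$ outside a set of dimension at most $Q-1-q$. Wherever it does, every blowup of $E$ is invariant under $\partial_t$, and so is a cylinder $E'\times\R_t$.

The base $E'$ minimises euclidean perimeter in $\R^{2n}$. Indeed, replacing it by a competitor over $|t|<R$ changes the perimeter by $2R$ times the euclidean difference, plus a term independent of $R$. By \cite{Fed70}, the singular set of $E'$ is empty or of dimension at most $2n-8$. The product of a euclidean ball of radius $r$ with a unit interval in $t$ is covered by $O(r^{-2})$ balls of $d$-radius $O(r)$. So $\Sing(E'\times\R)$ is empty or of dimension at most $Q-8$.

We conclude by Federer's reduction argument. Suppose $\mathcal H^a(\Sing E)>0$ for some $a>Q-1-q$. At $\mathcal H^a$-almost every point of $\Sing E$, the Hausdorff content $\mathcal H^a_\infty$ of $\Sing E$ has positive upper density \cite[2.10.19]{Fed69}, and all blowups are cylinders. Blow up at such a point along radii realising the upper density. By \eqref{usc}, we obtain $\mathcal H^a_\infty(\Sing(E'\times\R))>0$, which is impossible as $a>Q-8$. Letting $q\to(3n+1)/(n+1)$ completes the proof.
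\end{proof}

\begin{remark}
The set $\{t<\langle x,y\rangle\}$ is a perimeter minimiser, being calibrated by the divergence free field $-\sum_iy_iX_i/|y|$. Its characteristic set $\{y=0,\ t=0\}$, which we count as singular, has dimension $n$. On $\bbH^2$ the optimal bound in Theorem \ref{thm3} therefore lies between $2$ and $8/3$.
\end{remark}

\begin{thebibliography}{APPV23}

\bibitem[AKL09]{AKL09} L. Ambrosio, B. Kleiner and E. Le Donne, \emph{Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane}, J. Geom. Anal. 19 (2009).

\bibitem[APPV23]{APPV23} G. Antonelli, E. Pasqualetto, M. Pozzetta and I. Y. Violo, \emph{Topological regularity of isoperimetric sets in PI spaces having a deformation property}, preprint (2023).

\bibitem[Bon69]{Bon69} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).

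\bibitem[Cam64]{Cam64} S. Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa 18 (1964).

\bibitem[CCM10]{CCM10} L. Capogna, G. Citti and M. Manfredini, \emph{Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\bbH^n$, $n>1$}, J. Reine Angew. Math. 648 (2010).

\bibitem[CKL26a]{CKL26a} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{The isoperimetric inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905.

\bibitem[CKL26b]{CKL26b} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.

\bibitem[DG57]{DG57} E. De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino 3 (1957).

\bibitem[DG61]{DG61} E. De Giorgi, \emph{Frontiere orientate di misura minima}, Sem. Mat. Scuola Norm. Sup. Pisa (1961).

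\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer (1969).

\bibitem[Fed70]{Fed70} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970).

\bibitem[FSSC96]{FSSC96} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Meyers-Serrin type theorems and relaxation of variational integrals depending on vector fields}, Houston J. Math. 22 (1996).

\bibitem[GN96]{GN96} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot-Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996).

\bibitem[GMT83]{GMT83} E. Gonzalez, U. Massari and I. Tamanini, \emph{On the regularity of boundaries of sets minimizing perimeter with a volume constraint}, Indiana Univ. Math. J. 32 (1983).

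\bibitem[LNPV25]{LNPV25} E. Le Donne, L. Nalon, N. Paddeu and S. Verzellesi, \emph{Hypergenerated Carnot groups}, preprint (2025).

\bibitem[LR03]{LR03} G. P. Leonardi and S. Rigot, \emph{Isoperimetric sets on Carnot groups}, Houston J. Math. 29 (2003).

\bibitem[Mon14a]{Mon14a} R. Monti, \emph{Isoperimetric problem and minimal surfaces in the Heisenberg group}, lecture notes (2014).

\bibitem[Mon14b]{Mon14b} R. Monti, \emph{Lipschitz approximation of $\bbH$-perimeter minimizing boundaries}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem[Mon15]{Mon15} R. Monti, \emph{Minimal surfaces and harmonic functions in the Heisenberg group}, Nonlinear Anal. 126 (2015).

\bibitem[MS17]{MS17} R. Monti and G. Stefani, \emph{Improved Lipschitz approximation of $H$-perimeter minimizing boundaries}, J. Math. Pures Appl. 108 (2017).

\bibitem[MV15]{MV15} R. Monti and D. Vittone, \emph{Height estimate and slicing formulas in the Heisenberg group}, Anal. PDE 8 (2015).

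\bibitem[Mor03]{Mor03} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[NSW85]{NSW85} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: basic properties}, Acta Math. 155 (1985).

\bibitem[PSV23]{PSV23} A. Pinamonti, G. Stefani and S. Verzellesi, \emph{Lipschitz approximation of almost $\G$-perimeter minimizing boundaries in plentiful groups}, preprint (2023).

\bibitem[Qiu24]{Qiu24} Y. Qiu, \emph{Optimal subelliptic super-Poincar\'e and isoperimetric inequalities on stratified Lie groups}, preprint (2024).

\bibitem[Sav07]{Sav07} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[SSA77]{SSA77} R. Schoen, L. Simon and F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977).

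\end{thebibliography}

\end{document}
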